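\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Junctions of any number of harmonic graphs]{Cones and partial regularity for junctions of any number of harmonic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the two-dimensional minimizing cones of the De Silva--Savin energy for any number $N$ of harmonic graphs with junctions. Outside a closed set of codimension three, the junctions of a minimizer are $C^{1,\alpha}$ deformations of explicit polyhedral models. Codimension three is optimal when $N$ is large.
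\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the junctions formed by $N$ elastic membranes which adhere to one another, in the variational model of De Silva and Savin \cite{DS}. They described the junctions of codimension one for every $N$, and those of codimension two for $N=3$. We describe the junctions of codimension two for every $N$, and we prove regularity near a family of junctions of arbitrary codimension.

\subsection{The model}
The membranes are the graphs of functions $u_1\ge\dots\ge u_N$ in $H^1(\Omega)$, $\Omega\subset\R^n$. The energy of $U=(u_1,\dots,u_N)$ is
\[
J_N(U,\Omega):=\int_\Omega\big(|\nabla U|^2+W(U)\big)\,dx,\qquad W(U):=\sum_{j=1}^{N-1}\chi_{\{u_j>u_{j+1}\}}.
\]
A \emph{minimizer} minimizes $J_N$ with respect to compactly supported perturbations which preserve the ordering. Its free boundaries are $\Gamma_j:=\p\{u_j>u_{j+1}\}\cap\Omega$. The average of the components of a minimizer is harmonic and may be subtracted, so we always assume that $U$ takes values in
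\[
\C:=\{z\in E:\ z_1\ge\dots\ge z_N\},\qquad E:=\Big\{z\in\R^N:\ \sum z_i=0\Big\}.
\]
A \emph{minimizing cone} is such a minimizer in $\R^n$ which is homogeneous of degree one.

\subsection{Some related works}
For $N=2$ the problem is the one-phase problem of Alt and Caffarelli \cite{AC}. Its singular set has dimension at most $n-5$ by Jerison and Savin \cite{JS}, and at most $n-7$ according to the recent preprint \cite{O}. The latter bound is attained by the cone of De Silva and Jerison \cite{DJ}.

For general $N$, it is shown in \cite{DS} that the $\Gamma_j$ are analytic outside a closed set of dimension at most $n-2$. For $N=3$ the same paper shows, by elimination, that there is just one genuinely two-dimensional minimizing cone $V_0$. It then proves $C^{1,\alpha}$ regularity near $V_0$, and bounds the dimension of the remaining points by $n-3$. We know of no earlier description of the points of codimension two when $N\ge4$. Ordered membranes under external forces were studied by Savin and Yu \cite{SY1,SY2}, and Ma \cite{Ma} recently introduced an Alt--Phillips energy which interpolates between the two models.

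Our results parallel those of Taylor \cite{T} for soap films. In that setting, cones over simplices are calibrated (Lawlor and Morgan \cite{LM}), and further minimizing polyhedral cones appear in higher dimensions (Brakke \cite{Bra}). Regularity of minimal surfaces near polyhedral cones was studied by Colombo, Edelen and Spolaor \cite{CES}.

\subsection{Main results}
For $G\subset\{1,\dots,N-1\}$ let
\[
E_G:=\{z\in E:\ z_j=z_{j+1}\text{ for all }j\notin G\},
\]
a subspace of dimension $|G|$. We denote by $\Pi_G$ the orthogonal projection onto $E_G$, and by $P:E\to\C$ the nearest point projection onto $\C$. Constants which depend only on $n$ and $N$ are called universal.

\begin{defn}
Let $\OO_G$ be the set of linear maps $A:\R^n\to E$ with $AA^T=\Pi_G$. For $A\in\OO_G$ we call
\[
V_A(x):=P(Ax)
\]
a \emph{projection cone} of rank $|G|$.
\end{defn}

The rank is at most $n$, and $G$ determines $V_A$ up to an orthogonal change of variables. Rank one gives the half-space solutions. If $n=2$ and $G=\{j,k\}$, $j<k$, then $\{u_j>u_{j+1}\}$ and $\{u_k>u_{k+1}\}$ are sectors of opening $\frac\pi2+\theta$ which overlap in a sector of opening $\theta$, where
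\begin{equation}\label{angle}
\cos\theta=\sqrt{\frac{j(N-k)}{k(N-j)}}.
\end{equation}
All the other pairs of consecutive membranes coincide. For $N=3$ this is the cone $V_0$.

\begin{thm}\label{Tmin}
Every projection cone is a minimizer.
\end{thm}

In the plane the converse holds.

\begin{thm}[2d cones]\label{T2d}
Let $n=2$ and $N\ge2$. Every minimizing cone is a projection cone. Thus, up to rotations and reflections, there is exactly one minimizing cone for each set $G$ with $|G|\le2$, and there is no other.
\end{thm}

The next theorem holds for every rank.

\begin{thm}[Regularity near projection cones]\label{Teps}
There are universal $\alpha,\rho\in(0,1)$ with the following property. For each $\delta>0$ there is $\eps=\eps(\delta,n,N)>0$ such that, if $U$ is a minimizer in $B_1$, $V_A$ is a projection cone and $\|U-V_A\|_{L^\infty(B_1)}\le\eps$, then
\[
U=V_A\circ\Psi\quad\text{in }B_\rho,\qquad\text{with}\qquad\|\Psi-\mathrm{id}\|_{C^{1,\alpha}(B_\rho)}\le\delta.
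\]
\end{thm}

A \emph{cluster} of $U$ at $x_0$ is a maximal group of membranes which coincide at $x_0$, with their average subtracted. Near $x_0$ the clusters do not interact, and each of them is a minimizer for its own number of membranes. We say that $x_0$ is \emph{regular} if each cluster at $x_0$ has a blow-up which is a projection cone. The set of the other points is denoted by $\Sigma$.

\begin{thm}[Partial regularity]\label{TPR}
Let $N\ge2$ and let $U$ be a minimizer in $B_1\subset\R^n$. Near a regular point each cluster has the form $V_A\circ\Psi$, with $\Psi$ a $C^{1,\alpha}$ diffeomorphism. The set $\Sigma$ is relatively closed, it is empty if $n\le2$, it is locally finite if $n=3$, and
\[
\dim_{\mathcal H}\Sigma\le n-3\qquad\text{if }n\ge3.
\]
\end{thm}

The regular points at which some cluster has rank at least three lie locally on finitely many $C^{1,\alpha}$ submanifolds of codimension at least three. Hence only ranks $0$, $1$ and $2$ occur outside a closed set of dimension at most $n-3$. This extends \cite[Theorems 1.5--1.8]{DS} from $N=3$ to all $N$. In this form the bound $n-3$ is attained for every $N\ge4$, by a projection cone of rank three.

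Since Theorem \ref{Teps} covers all ranks, one may hope that Theorem \ref{T2d} persists in dimension three, and that $\Sigma$ itself is smaller. This is false.

\begin{thm}[Sharpness]\label{Tsharp}
There is $N_0$ such that, for every $N\ge N_0$, there is a piecewise linear minimizing cone in $\R^3$ which is not a projection cone. Consequently, for $N\ge N_0$ and every $n\ge3$ there is a minimizer with $\dim_{\mathcal H}\Sigma=n-3$.
\end{thm}

We do not determine the optimal bound for $\dim_{\mathcal H}\Sigma$ when $3\le N<N_0$. In particular, for $N=3$ our bound is the one of \cite{DS}.

The proofs start from a calibration identity, which writes $J_N$ as a null Lagrangian plus a nonnegative excess. Theorem \ref{Teps} follows from a decay estimate for this excess, in the manner of De Giorgi. For Theorem \ref{T2d} we associate to a planar cone a convex polytope in $\R^3$, and we translate the sheets of the cone independently, with a logarithmic cutoff. Such a cutoff is used in \cite{DS} to exclude one particular cone, and De Lellis and Glaudo \cite{DG} use it to move the faces of soap film cones. We show that the resulting change of energy is a superharmonic function of the translation parameters, so it cannot have a minimum at the origin unless the polytope is a simplex. The positivity behind this is a form of the Hodge--Riemann relations for polytopes of McMullen \cite{Mc}, and is closely related to a theorem of Izmestiev and Schlenker \cite{IS}. We derive what we need from the signature of the Hessian of the volume.

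Section \ref{S2} contains preliminaries and the calibration. Theorem \ref{Teps} is proved in Section \ref{S3} and Theorem \ref{T2d} in Section \ref{S4}. We deduce Theorem \ref{TPR} in Section \ref{S5}, and we construct the cone of Theorem \ref{Tsharp} in Section \ref{S6}.

\section{Preliminaries and calibration}\label{S2}

\subsection{Known properties of minimizers}
We use the following results from \cite{DS}, with the numbering of the arXiv version. A blow-up at $x_0$ is a limit of $U(x_0+rx)/r$ along a sequence $r\to0$.

\begin{thm}[De Silva--Savin]\label{known}
Let $U$ be a minimizer in $B_1$.
\begin{enumerate}
\item[(i)] If $u_j>u_{j+1}$ in an open set, then there $(u_1,\dots,u_j)$ and $(u_{j+1},\dots,u_N)$ minimize $J_j$ and $J_{N-j}$, and their averages are harmonic \textup{(Lemmas 2.3, 2.5)}.
\item[(ii)] $\|U\|_{C^{0,1}(B_{1/2})}\le C(1+\|U\|_{L^2(B_1)})$ \textup{(Theorem 1.1)}.
\item[(iii)] If $0\in\p\{|U|>0\}$, then $\max_{B_r}|U|\ge cr$ for $r<1$ \textup{(Lemma 2.14)}.
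\item[(iv)] Locally uniform limits of minimizers are minimizers, and the energies on interior balls converge \textup{(Proposition 2.11)}.
\item[(v)] If $U(0)=0$, every blow-up at $0$ is a minimizing cone \textup{(Section 3)}.
\item[(vi)] A function is a minimizer if and only if its trivial extension in one more variable is a minimizer \textup{(Lemma 5.2)}.
\item[(vii)] A nonzero minimizing cone in $\R$ vanishes on one half-line and has two branches on the other, where $|U'|=1$ \textup{(Section 4)}. That is, it is a projection cone of rank one.
\end{enumerate}
\end{thm}

\subsection{The projection onto $\C$}
For $z\in E$ we introduce the partial sums, the gaps and the set of open gaps,
\[
s_j(z):=z_1+\dots+z_j,\qquad g_j(z):=z_j-z_{j+1},\qquad F(z):=\{j:\ g_j(z)>0\}.
\]
Then $s_0=s_N=0$, $g_j=2s_j-s_{j-1}-s_{j+1}$, and $W=|F|$ on $\C$. Thus $z\in\C$ means that $j\mapsto s_j(z)$ is concave. The partial sums of $\Pi_Fz$ interpolate those of $z$ linearly between the nodes $F\cup\{0,N\}$. Let $\omega_j$ be the unit vector of $\C\cap E_{\{j\}}$. Then $\omega_j\cdot z$ is a positive multiple of $s_j(z)$, and for $j<k$ the product $\omega_j\cdot\omega_k$ is the right-hand side of \eqref{angle}.

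\begin{lem}\label{LP}
Let $G\subset\{1,\dots,N-1\}$.
\begin{enumerate}
\item[(a)] $z=Py$ if and only if $z\in\C$ and $s_j(z)\ge s_j(y)$ for all $j$, with equality for $j\in F(z)$. In particular $Py=\Pi_{F(Py)}y$ and $P(E_G)\subset E_G$. For $y\in E_G$ and $j\in G$ we have $g_j(Py)>0$ if and only if
\begin{equation}\label{chord}
\frac{s_j(y)-s_a(y)}{j-a}-\frac{s_b(y)-s_j(y)}{b-j}>0\qquad\text{for all $a<j<b$ in $G\cup\{0,N\}$.}
\end{equation}
\item[(b)] The \emph{cells} $\{y\in E_G:F(Py)=F\}$, $F\subset G$, are simplicial cones. Each of their facets separates two cells $F$ and $F\cup\{j\}$, and has a unit normal $\xi$ with $\Pi_{F\cup\{j\}}-\Pi_F=\xi\otimes\xi$.
\item[(c)] If $M$ is a symmetric operator on $E_G$ and $\tr(\Pi_FM)=0$ for all $F\subset G$, then $M=0$.
\item[(d)] Let $b\in E_G$, $|b|\ge\eta>0$. There is $j\in G$ such that one of the following alternatives holds for all $y\in E_G$ with $|y-b|\le c\eta$.

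\emph{Splitting:} $g_j(Py)\ge c\eta$ and $Py=\Pi_{\{j\}}y+P'y'+P''y''$. Here $y=\Pi_{\{j\}}y+y'+y''$ is the orthogonal decomposition in which $y'$ and $y''$ are supported on the first $j$ and the last $N-j$ indices and have zero sum, and $P'$, $P''$ are the projections for $j$ and $N-j$ membranes.

\emph{Removal:} $g_j(Py)=0$ and $Py=P(\Pi_{G\setminus\{j\}}y)$.
\end{enumerate}
\end{lem}

\begin{proof}
The point $z=Py$ is characterized by $z\in\C$, $(y-z)\cdot z=0$ and $(y-z)\cdot z'\le0$ for all $z'\in\C$. Since $z\cdot z'=\sum s_j(z)g_j(z')$, this is the first claim in (a). It says that $s_j(Py)$ is the least concave majorant of $s_j(y)$, and the rest of (a) follows.

By (a), the cell $F$ is given by $g_j(\Pi_Fy)>0$ for $j\in F$, and $s_j(\Pi_Fy)\ge s_j(y)$ for $j\in G\setminus F$. Equality in these conditions means $\Pi_Fy=\Pi_{F\setminus\{j\}}y$ and $\Pi_Fy=\Pi_{F\cup\{j\}}y$, respectively. This gives (b).

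In (c), the choice $F=\{j\}$ gives $\omega_j\cdot M\omega_j=0$. Then $F=\{j,k\}$ gives $\omega_j\cdot M\omega_k=0$, because $\omega_j\cdot\omega_k\ne0$.

For (d), note that $|b|\le C\max_{j\in G}\big(g_j(Pb)+s_j(Pb-b)\big)$. Hence for some $j\in G$ either $g_j(Py)\ge c\eta$ or $s_j(Py-y)\ge c\eta$ for all $y$ near $b$. By (a), these cases give the two alternatives.
\end{proof}

\subsection{The calibration}
If $U\in H^1(\Omega;\C)$, then $\nabla g_j(U)=0$ a.e.\ on $\{g_j(U)=0\}$, that is $\nabla U=\Pi_{F(U)}\nabla U$ a.e. Therefore, for any linear map $A:\R^n\to E$,
\begin{equation}\label{cal}
e_A(U):=|\nabla U|^2+W(U)-2A:\nabla U=|\nabla U-\Pi_{F(U)}A|^2+\tau_A(F(U)),
\end{equation}
where matrices carry the Hilbert--Schmidt norm and
\[
\tau_A(F):=|F|-|\Pi_FA|^2=\tr\big(\Pi_F(\mathrm{Id}-AA^T)\big).
\]
The integral of $A:\nabla U$ depends only on the boundary values. Hence minimizing $J_N$ is the same as minimizing $\int e_A$.

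If $A\in\OO_G$, then $\tau_A(F)=0$ for $F\subset G$ and $\tau_A(F)\ge c$ otherwise. Moreover, if $y\in H^1(\Omega;E_G)$, then Lemma \ref{LP}(a) gives $\nabla(Py)=\Pi_{F(Py)}\nabla y$ a.e., so
\begin{equation}\label{ePy}
e_A(Py)=|\Pi_{F(Py)}(\nabla y-A)|^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Tmin}]
Subtracting the average of a competitor does not increase $J_N$, so we may assume that it takes values in $\C$. Then its excess $e_A$ is nonnegative, while $e_A(V_A)=0$ by \eqref{ePy}.
\end{proof}

\section{Regularity near projection cones}\label{S3}

In this section $A\in\OO_G$, and we assume $n\ge2$, as we may after adding a variable. The inductions are on the rank $|G|$, and they are carried out simultaneously for all numbers of membranes up to $N$.

\subsection{The linearized problem}
Set $F(x):=F(V_A(x))$ and $\Pi:=\Pi_{F(x)}$. By \eqref{ePy} the linearized energy is
\[
\int|\Pi\nabla\varphi|^2\,dx,\qquad\varphi\in H^1(B_1;E_G),
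\]
and we call its local minimizers \emph{solutions}. The quantity $|\Pi z|^2$ is comparable to $\sum_{j\in F(x)}s_j(z)^2$. So we identify $\varphi$ with the family of the restrictions of $s_j(\varphi)$ to the sets
\[
\mathcal S_j:=\{g_j(V_A)>0\},\qquad j\in G,
\]
which are convex cones by \eqref{chord}. If $\varphi$ is a solution, variations along $\omega_j$ show that $s_j(\varphi)$ is harmonic in $\mathcal S_j$. Near an interior point of the facet between the cells $F$ and $F\cup\{j\}$, the energy is the Dirichlet integral of $\Pi_F\varphi$ on both sides plus that of $\xi\cdot\varphi$ on one side. Hence $\Pi_F\varphi$ is harmonic across the facet, and $\xi\cdot\varphi$ satisfies the Neumann condition on it.

\begin{lem}\label{Llin}
There is a universal $\alpha_1\in(0,1]$ with the following property. If $\varphi$ is a solution in $B_1$, there are $a\in E_G$ and a linear map $B:\R^n\to E_G$ with $BA^T+AB^T=0$ and $|a|+|B|\le C\|\varphi\|_{H^1}$ such that, for $r\le1$,
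\begin{equation}\label{lindec}
\fint_{B_r}\Big(|\Pi(\nabla\varphi-B)|^2+r^{-2}|\Pi(\varphi-a-Bx)|^2\Big)\le Cr^{2\alpha_1}\|\varphi\|^2_{H^1}.
\end{equation}
Moreover, a solution in any ball $B_r(x_0)$ satisfies
\begin{equation}\label{lingrad}
\sup_{B_{r/2}(x_0)}|\Pi\nabla\varphi|^2\le C\fint_{B_r(x_0)}|\Pi\nabla\varphi|^2.
\end{equation}
\end{lem}

\begin{proof}
We use induction on $k=|G|$, the case $k=0$ being empty. Let $x_1$ be at distance $d>0$ from $\ker A$. By Lemma \ref{LP}(d), in $B_{cd}(x_1)$ the energy is a sum of energies of lower rank and possibly a Dirichlet integral. Hence
\begin{equation}\label{off}
\eqref{lingrad}\text{ holds in }B_r(x_1)\text{ for all }r\le cd.
\end{equation}

The form $\int_{\p B_1}|\Pi\nabla_{\p B_1}\Phi|^2$ on $\bigoplus_jH^1(\mathcal S_j\cap\p B_1)$ has discrete spectrum with respect to $\int_{\p B_1}|\Pi\Phi|^2$. Write the eigenvalues as $\gamma_i(\gamma_i+n-2)$, $\gamma_i\ge0$. By separation of variables, every solution in $B_1$ is an orthogonal series of homogeneous solutions $r^{\gamma_i}\Phi_i$. Those of degree $0$ are the constants. We claim that \emph{a nonzero homogeneous solution $\varphi$ of degree $\gamma\in(0,1]$ is linear}.

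If $\varphi=Bx$ is a solution, the Neumann conditions read $\xi\cdot BA^T\xi=0$. Adding them gives $\tr(\Pi_FBA^T)=0$ for all $F\subset G$, so $BA^T+AB^T=0$ by Lemma \ref{LP}(c). Thus the claim implies \eqref{lindec}, with $\alpha_1$ given by the first degree larger than $1$. The series also shows that on balls centered on $\ker A$ the averages of $|\Pi\nabla\varphi|^2$ are nondecreasing in the radius. Together with \eqref{off}, this implies \eqref{lingrad}.

We prove the claim. By difference quotients, a derivative of $\varphi$ in a direction of $\ker A$ is again a solution. Its degree is $\gamma-1\le0$, so it vanishes if $\gamma<1$ and is constant if $\gamma=1$. After subtracting a linear solution, we may therefore assume that the domain is $E_G$ and that $A$ is the identity. If $k=1$, the Neumann condition gives $\varphi=0$.

Let $k=2$, and place the two generators $\omega,\omega'$ of $\C\cap E_G$ at the polar angles $\vartheta=\mp\theta/2$, with $\theta\in(0,\frac\pi2)$. The two sectors are $(-\frac{\theta+\pi}2,\frac\theta2)$ and $(-\frac\theta2,\frac{\theta+\pi}2)$. The conditions on the two outer rays give
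\[
\omega\cdot\varphi=\mu\,r^\gamma\cos\gamma\big(\tfrac{\theta+\pi}2+\vartheta\big),\qquad
\omega'\cdot\varphi=\mu'\,r^\gamma\cos\gamma\big(\tfrac{\theta+\pi}2-\vartheta\big).
\]
At $\vartheta=\theta/2$ the Neumann condition holds for $(\omega-\cos\theta\,\omega')\cdot\varphi$, and the symmetric condition holds at $-\theta/2$. This system for $(\mu,\mu')$ has a nonzero solution only if
\[
\sin\big(\gamma(\tfrac\pi2+\theta)\big)=\pm\cos\theta\,\sin\big(\gamma\tfrac\pi2\big).
\]
Since $t\cot t$ decreases on $(0,\pi)$, the quotient of the two sines is strictly decreasing for $\gamma\in(0,1]$, and it equals $\cos\theta$ at $\gamma=1$. Hence $\gamma=1$, and $\varphi$ is linear.

Let $k\ge3$, and let $\Phi$ be the restriction of $\varphi$ to the unit sphere, with eigenvalue $\lambda=\gamma(\gamma+k-2)$. Below, derivatives are taken on the sphere. The function $h:=|\Pi\nabla\Phi|^2$ is bounded by \eqref{off}, and in each cell Bochner's formula reads
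\[
\tfrac12\Delta h=|\Pi\nabla^2\Phi|^2+(k-2-\lambda)h.
\]
Across a facet, $h$ changes by $|\nabla(\xi\cdot\Phi)|^2$, whose normal derivative vanishes by even reflection. So if $\zeta$ is a cutoff which vanishes near the faces of codimension two, we can integrate by parts in each cell and the boundary terms cancel:
\[
\int\zeta^2\big(|\Pi\nabla^2\Phi|^2+(k-2-\lambda)h\big)\le2\int\zeta|\nabla\zeta|\,h^{1/2}\,|\Pi\nabla^2\Phi|.
\]
Those faces have zero capacity, so we can let $\zeta\to1$ with $\int|\nabla\zeta|^2\to0$. Using the trace inequality for the Hessian, we get
\[
\frac{\lambda^2}{k-1}\int|\Pi\Phi|^2\le\int|\Pi\nabla^2\Phi|^2\le(\lambda-k+2)\,\lambda\int|\Pi\Phi|^2.
\]
Hence $\lambda\ge k-1$, that is $\gamma=1$, and equality holds throughout. Then $\Pi\nabla^2\Phi$ is $-\Pi\Phi$ times the metric, so $\Pi\varphi$ is linear in each cell. Since $s_j(\varphi)$ is harmonic in the connected set $\mathcal S_j$, it is linear there.
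\end{proof}

\subsection{Approximation by projections}
For a minimizer $U$ in $B_1$ and $b\in E_G$ we define
\[
\E=\E(U,A,b):=\fint_{B_1}\Big(e_A(U)+|U-P(Ax+b)|^2\Big)dx.
\]
If $|b|\le M$ and $\E\le1$, then Theorem \ref{known}(ii) bounds $\nabla U$ in $B_{1/2}$ by a constant $C_M$, and therefore
\begin{equation}\label{unif}
\|U-P(Ax+b)\|_{L^\infty(B_{1/2})}\le C_M\,\E^{\frac1{n+2}}.
\end{equation}

Assume $G\ne\emptyset$, fix a unit vector $v\in E_G$ with $F(v)=G$, and set $\nu:=A^Tv$. By concavity there is $c_0>0$ such that, for all $F\subset G$,
\[
g_j(\Pi_Fv)\ge c_0\quad\text{if }j\in F,\qquad s_j(v-\Pi_Fv)\ge c_0\quad\text{if }j\in G\setminus F.
\]
For $j\in G$ put
\[
\Omega_j:=\{g_j(U)>0\},\qquad\sigma_j:=s_j(U-Ax-b),
\]
and write $e=e_A(U)$. We use \eqref{cal}, and the fact that $e\ge c$ where $F(U)\not\subset G$, to obtain
\begin{align}
|\nabla\sigma_j|\le C\sqrt e,\qquad\p_\nu g_j(U)&\ge c_0-C\sqrt e&&\text{a.e.\ in }\Omega_j,\label{R1}\\
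\p_\nu\sigma_j&\le-c_0+C\sqrt e&&\text{a.e.\ outside }\Omega_j.\label{R2}
\end{align}
For $h\ge0$ let $\mathcal M_\nu h(x):=\sup_{t>0}\frac1t\int_0^th(x+s\nu)\,ds$. The weak type inequality on each line gives $|\{\mathcal M_\nu h>\delta\}|\le C\delta^{-1}\int h$. Fix a small universal $\delta_0$, and let $Z_0$ be the union of $\{\mathcal M_\nu(e\chi_{B_{1/2}})>\delta_0\}$ with the null set of lines on which \eqref{R1}--\eqref{R2} do not hold a.e. Then $|Z_0|\le C\E$. Integrating \eqref{R1} up to the first exit from $\Omega_j$, we see that there is no such exit, and that
\begin{equation}\label{ray}
g_j(U(x+t\nu))\ge g_j(U(x))+\tfrac12c_0t\qquad\text{if }x\in\Omega_j\setminus Z_0,\ \ t\ge0,\ \ x,\,x+t\nu\in B_{1/2}.
\end{equation}

Choose coordinates with $\nu=e_n$. Since $V_A(t\nu)=tv$ for $t>0$, we can fix a small universal $\rho$ such that, with
\[
Q:=\{|x'|<\rho,\ |x_n|<\tfrac14\},\qquad Q^+:=Q\cap\{x_n>\tfrac18\},
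\]
we have $g_j(V_A)\ge c$ in $Q^+$ for all $j\in G$.

\begin{lem}\label{Lapp}
If $|b|$ and $\E$ are small, there are a map $y:Q\to E_G$ with universal Lipschitz constant and a set $Z\subset Q$ such that
\[
U=Py\quad\text{in }Q\setminus Z,\qquad|Z|+\|y-Ax-b\|^2_{H^1(Q)}\le C\E.
\]
\end{lem}

\begin{proof}
By \eqref{unif}, both $U$ and $P(Ax+b)$ have all the gaps $j\in G$ open in $Q^+$. By \eqref{ray} and the Lipschitz bound, there is a universal $\kappa>0$ such that the cone $\{x+w:|w'|<\kappa w_n\}\cap Q$ lies in $\Omega_j$ whenever $x\in Q^+\cup(Q\cap\Omega_j\setminus Z_0)$. The union of these cones is a set
\[
D_j=\{x\in Q:\ x_n>\psi_j(x')\}\subset\Omega_j,\qquad|\nabla\psi_j|\le\kappa^{-1},\quad-\tfrac14\le\psi_j\le\tfrac18,
\]
and $Q\cap\Omega_j\setminus Z_0\subset\overline D_j$. In $Q^+$ we have $\sigma_j=s_j(U-P(Ax+b))$. So \eqref{R1} and Poincar\'e's inequality give $\|\sigma_j\|^2_{H^1(D_j)}\le C\E$. Let $\tilde\sigma_j=\sigma_j$ in $D_j$, and
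\[
\tilde\sigma_j(x):=\sigma_j\big(x',\psi_j(x')+\tfrac14(\psi_j(x')-x_n)\big)\qquad\text{in }Q\setminus D_j.
\]
Define $y:Q\to E_G$ by $s_j(y-Ax-b)=\tilde\sigma_j$, $j\in G$. It satisfies the stated bounds. Let $Z$ be the set of points of $Q$ which lie in $Z_0$, or where $F(U)\not\subset G$, or where
\[
\mathcal M_\nu\big((\chi_{Z_0}+|\nabla y-A|^2)\chi_Q\big)>\delta_0.
\]
Then $|Z|\le C\E$.

Let $x\in Q\setminus Z$ and $j\in G$. If $x\in\Omega_j$, then $x\in\overline D_j$ and $s_j(U-y)(x)=0$. Otherwise, let $x+t\nu$ be the first point of the ray in $\overline D_j$, where $s_j(U-y)=0$. The earlier points of the ray which belong to $\Omega_j$ lie in $Z_0$. Hence on this segment \eqref{R1}--\eqref{R2} give
\[
\p_\nu s_j(U-y)\le-c_0+c_0\chi_{Z_0}+C\sqrt e+C|\nabla y-A|.
\]
The average of the right-hand side is negative if $\delta_0$ is small, so $s_j(U-y)(x)\ge0$. Since $U(x),y(x)\in E_G$, this inequality extends to all $j$ by linear interpolation. By Lemma \ref{LP}(a), $U(x)=Py(x)$.
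\end{proof}

\subsection{Decay of the excess}
We fix $\alpha\in(0,\alpha_1)$, and write $U_r(x):=U(rx)/r$.

\begin{lem}\label{Limp}
There are universal $\theta,\eta,\eps_0\in(0,1)$ such that, if $G\ne\emptyset$, $|b|\le\eta$ and $\E\le\eps_0$, then there are $A'\in\OO_G$ and $b'\in E_G$ with
\[
|A'-A|+|b'-b|\le C\sqrt\E,\qquad\E(U_\theta,A',b'/\theta)\le\theta^{2\alpha}\E.
\]
\end{lem}

\begin{proof}
The constants $\theta$ and $C$ will come from Lemma \ref{Llin}. Suppose that the conclusion fails for sequences $U_m$, $b_m\to0$ with $\eps_m^2:=\E(U_m,A,b_m)\to0$. After a rotation, $A$ does not depend on $m$. Lemma \ref{Lapp} provides sets $Z_m$ and maps
\[
y_m=Ax+b_m+\eps_m\varphi_m.
\]
Along a subsequence, $\varphi_m\to\varphi$ weakly in $H^1(B_\rho)$ and strongly in $L^2$, with $\|\varphi\|_{H^1}\le C$. We may also assume that the densities $\eps_m^{-2}(e_A(U_m)+\chi_{Z_m})+|\nabla\varphi_m|^2$ converge weakly to a finite measure $\mu$. The function $U_m-Py_m$ is uniformly Lipschitz and vanishes outside $Z_m$. Hence
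\begin{equation}\label{close}
\|U_m-Py_m\|_{L^\infty}\to0,\qquad\|U_m-Py_m\|_{L^2}=o(\eps_m).
\end{equation}
For a.e.\ $x$ the point $Ax$ is interior to a cell, so $F(U_m)=F(Py_m)=F(x)$ outside a set whose measure tends to $0$. Therefore
\begin{equation}\label{weak}
\eps_m^{-1}\big(\nabla U_m-\Pi_{F(U_m)}A\big)\rightharpoonup\Pi\nabla\varphi\qquad\text{in }L^2(B_\rho).
\end{equation}
Indeed, the left-hand side is bounded in $L^2$, and it equals $\Pi\nabla\varphi_m$ a.e.\ outside a set whose measure tends to $0$.

Fix $r\in(\rho/2,\rho)$ with $\mu(\p B_r)=0$, and let $\psi\in H^1(B_\rho;E_G)$ agree with $\varphi$ outside $B_r$. For small $t>0$ take cutoffs $\zeta_1,\zeta_2$ with values in $[0,1]$, such that $\zeta_1=1$ in $B_r$, $\zeta_1=0$ outside $B_{r+t}$, $\zeta_2=1$ in $B_{r+t}$ and $\zeta_2=0$ outside $B_{r+2t}$. We compare $U_m$ with
\[
\tilde U_m:=(1-\zeta_2)U_m+\zeta_2\,P\big(y_m+\eps_m\zeta_1(\psi-\varphi_m)\big).
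\]
In $B_{r+t}$ the excess of $\tilde U_m$ is given by \eqref{ePy}. In $B_{r+2t}\setminus B_{r+t}$ we have $\tilde U_m=U_m$ outside $Z_m$, and on $Z_m$ the excess is bounded by a universal constant for large $m$, by \eqref{close}. Minimality gives
\[
\limsup_m\,\eps_m^{-2}\int_{B_r}e_A(U_m)\le\int_{B_r}|\Pi\nabla\psi|^2+C\mu\big(\overline B_{r+2t}\setminus B_r\big)+C\int_{B_{r+t}\setminus B_r}|\nabla\psi|^2.
\]
We let $t\to0$ and compare with \eqref{weak}. It follows that $\varphi$ is a solution in $B_r$. The choice $\psi=\varphi$ shows in addition that the convergence in \eqref{weak} is strong in $L^2(B_r)$, and that $\eps_m^{-2}\tau_A(F(U_m))\to0$ in $L^1(B_r)$.

Let $a,B$ be given by Lemma \ref{Llin}. Since $BA^T+AB^T=0$, there is $A'_m\in\OO_G$ with $A_m'=A+\eps_mB+O(\eps_m^2)$, and $\tau_{A'_m}=\tau_A$. Set $b_m':=b_m+\eps_ma$. The map $P$ is $1$-Lipschitz and equals $\Pi_F$ on the cell $F$. So by \eqref{close},
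\[
\eps_m^{-1}\big(U_m-P(A_m'x+b_m')\big)\to\Pi(\varphi-a-Bx)\qquad\text{in }L^2(B_r).
\]
Altogether, \eqref{lindec} gives
\[
\limsup_m\,\eps_m^{-2}\,\E\big((U_m)_\theta,A'_m,b_m'/\theta\big)\le C\theta^{2\alpha_1}.
\]
This is less than $\theta^{2\alpha}$ if $\theta<\rho/2$ is small and universal, a contradiction.
\end{proof}

\begin{prop}\label{Pdec}
For each $M$ there are $\eps_M,C_M>0$ such that, if $|b|\le M$ and $\E\le\eps_M$, then $0$ is a regular point of $U$, and there is a linear map $A_0:\R^n\to E_G$ with $|A_0-A|\le C_M\sqrt\E$ and
\begin{equation}\label{camp}
\fint_{B_r}\Big(|\nabla U-\Pi_{F(U)}A_0|^2+\chi_{\{F(U)\not\subset G\}}\Big)\le C_M\,\E\,r^{2\alpha}\qquad\text{for all }r\le1.
\end{equation}
\end{prop}

\begin{proof}
We use induction on $|G|$. If $G=\emptyset$, then $U$ is uniformly small in $B_{1/2}$ and $|\{U\ne0\}|\le C\E$. So $U=0$ in $B_{1/4}$ by Theorem \ref{known}(iii), and the conclusion holds. Let $G\neq\emptyset$.

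\emph{Case 1: $|b|>\eta$.} There is a universal $r_0<1/8$ such that one alternative of Lemma \ref{LP}(d) holds for $y=Ax+b$, $x\in B_{2r_0}$.

In the splitting alternative, $g_j(U)>0$ in $B_{r_0}$ by \eqref{unif}. By Theorem \ref{known}(i), $U=h+U'+U''$, where $h=\Pi_{\{j\}}U$ is harmonic and $U'$, $U''$ are minimizers for $j$ and $N-j$ membranes. All the $\Pi_F$ with $j\in F$ respect this decomposition. Hence the corresponding components $A'$, $A''$ of $A$ define projection cones whose ranks add up to $|G|-1$, and
\[
e_A(U)=|\nabla h-\Pi_{\{j\}}A|^2+e_{A'}(U')+e_{A''}(U'').
\]
The model $P(Ax+b)$ splits in the same way. We apply the induction hypothesis to $U'_{r_0}$ and $U''_{r_0}$, with $M/r_0$ in place of $M$, and interior estimates to $h$. The conclusion follows with $A_0=\nabla h(0)+A_0'+A_0''$.

In the removal alternative, the gap $j$ of the model is closed in $B_{2r_0}$. Then \eqref{unif} and \eqref{ray}, with $t=r_0$, show that $\Omega_j\cap B_{r_0}\subset Z_0$. So this set has measure at most $C\E$. Put $\tilde G=G\setminus\{j\}$, $\tilde A=\Pi_{\tilde G}A\in\OO_{\tilde G}$ and $\tilde b=\Pi_{\tilde G}b$. The model is unchanged in $B_{r_0}$, and $e_{\tilde A}(U)\le C(e_A(U)+\chi_{\Omega_j})$. Thus $\E(U_{r_0},\tilde A,\tilde b/r_0)\le C\E$, and the induction hypothesis provides a map $\tilde A_0$. We take $A_0=\tilde A_0+A-\tilde A$, and note that $\Pi_FA_0=\Pi_F\tilde A_0$ for $F\subset\tilde G$.

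\emph{Case 2: $|b|\le\eta$.} We iterate Lemma \ref{Limp}. As long as the previous translation parameters have norm at most $\eta$, we obtain $A_m$, $b_m$ with
\[
\E(U_{\theta^m},A_m,b_m)\le\theta^{2\alpha m}\E,\qquad|A_{m}-A_{m-1}|+|\theta b_{m}-b_{m-1}|\le C\theta^{\alpha m}\sqrt\E.
\]
If $|b_m|>\eta$ for a first $m$, then $|b_m|\le2/\theta$, and Case 1 applies to $U_{\theta^m}$. It provides $A_0$ with $|A_0-A_l|\le C\theta^{\alpha l}\sqrt\E$ for $l\le m$, and \eqref{camp} follows at all scales. If there is no such $m$, then $A_m$ converges geometrically to some $A_0\in\OO_G$, which gives \eqref{camp}. Moreover $\limsup|b_m|\le\theta\limsup|b_m|$, so $b_m\to0$. Hence $U(0)=0$ and $V_{A_0}$ is a blow-up of $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Teps}]
By Theorem \ref{known}(iv), $\int_{B_{3/4}}e_A(U)$ tends to $0$ with $\eps$. So we can apply Proposition \ref{Pdec} in each ball $B_{1/4}(x_0)$, $x_0\in B_{1/2}$, with $b=4Ax_0$ and with $\E$ bounded by a quantity $\E_0$ which tends to $0$ with $\eps$. We record that
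\begin{equation}\label{allreg}
\text{all points of $B_{1/2}$ are regular.}
\end{equation}
The open set $\{F(U)\not\subset G\}$ has density $0$ at each point of $B_{1/2}$, so it does not meet $B_{1/2}$. If $G=\emptyset$ we are done. Otherwise, \eqref{camp} at Lebesgue points gives $e_A(U)\le C\E_0$ a.e.\ in $B_{1/2}$.

Now we repeat the proof of Lemma \ref{Lapp}, with $b=0$. The set $Z_0$ is null, so $\Omega_j\cap Q$ is the Lipschitz domain $D_j$. On $D_j$ we have $s_j(\Pi_{F(U)}A_0)=s_j(A_0)$. Hence \eqref{camp} and Campanato's criterion give $\|\sigma_j\|_{C^{1,\alpha}(D_j)}\le C\sqrt{\E_0}$. We let $\tilde\sigma_j$ be a Whitney extension of $\sigma_j$, instead of the reflection. The resulting map satisfies $\|y-Ax\|_{C^{1,\alpha}(Q)}\le C\sqrt{\E_0}$. Then $Z$ is null, and $U=Py$ in $Q\supset B_\rho$. Finally, $y=A\Psi$ for $\Psi(x):=x+A^T(y(x)-Ax)$.
\end{proof}

\section{Two-dimensional cones}\label{S4}

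Here we prove Theorem \ref{T2d}. Throughout the section, $U$ is a minimizing cone in $\R^2$.

\subsection{The polytope of a cone}
Let $x_0\in\p B_1$. A blow-up of a cluster at $x_0$ is invariant in the direction $x_0$, so it is a projection cone of rank at most one, by Theorem \ref{known}(v)--(vii). By Theorem \ref{Teps}, near $x_0$ the cluster either vanishes or splits in two along a $C^1$ curve. By homogeneity this curve is the ray through $x_0$. Hence the free boundaries consist of finitely many rays. Between them $U$ is harmonic and homogeneous, so it is linear, and near $x_0$ each cluster coincides with its blow-up.

It follows that near $x_0$ each $s_k(U)$ is a linear function plus a nonnegative multiple of the positive part of a linear function. Being homogeneous, $s_k(U)$ is convex in $\R^2$. Therefore
\[
H(x,\lambda):=\max_{0\le k\le N}\big(s_k(U(x))-k\lambda\big)
\]
is the support function of a convex polytope $K\subset\R^3$. The graphs of the $u_i$ divide $\R^3$ into \emph{chambers}, namely the components of the sets $\{u_{k+1}(x)<\lambda<u_k(x)\}$, with $u_0=\infty$ and $u_{N+1}=-\infty$. In such a chamber $H=s_k(U)-k\lambda$ is linear. So the chambers are the interiors of the normal cones at the vertices of $K$. We write these vertices as
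\[
X_v=(S_v,-t_v),\qquad S_v\in\R^2,\quad t_v\in\{0,\dots,N\},\quad v\in\V,
\]
and we call $t_v$ the \emph{height} of $v$. There is one vertex of height $0$ and one of height $N$, and both have $S_v=0$.

If $\dim K\le2$, the $S_v$ lie on a line through the origin. Then $U$ depends on one variable, and it is a projection cone. \emph{From now on we assume that $\dim K=3$.} At most three chambers meet at any point other than the origin, and they have distinct heights. Hence every facet of $K$ is a triangle whose vertices have distinct heights.

An edge $vw$ with $t_v<t_w$ corresponds to a sheet of $t_w-t_v$ coinciding membranes, with gradient $(S_w-S_v)/(t_w-t_v)$. Set
\[
\kappa_{vw}:=\frac{|S_w-S_v|^2}{t_w-t_v}-1,\qquad\kappa_{wv}:=-\kappa_{vw}.
\]
A facet $uvw$ with $t_u<t_v<t_w$ corresponds to a junction, where the energy density $|\nabla U|^2$ of the cluster jumps by $1$, by Theorem \ref{known}(vii). This says that $\kappa_{uv}+\kappa_{vw}=\kappa_{uw}$. Since $\p K$ is simply connected, there are numbers $p_v$ with $\kappa_{vw}=p_w-p_v$ on all edges. Thus the symmetric matrix
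\begin{equation}\label{defd}
d_{vw}:=|t_v-t_w|-|S_v-S_w|^2+(t_v-t_w)(p_v-p_w)
\end{equation}
vanishes on the diagonal and on the edges of $K$.

\begin{lem}\label{Ld0}
If $d=0$, then $U$ is a projection cone.
\end{lem}

\begin{proof}
By \eqref{defd} the heights are distinct. Let $G$ be the set of heights other than $0$ and $N$, and define $A:\R^2\to E_G$ by $s_{t_v}(Ax)=S_v\cdot x$. Then $U=P(Ax)$, since $s_k(U(x))$ is the least concave majorant of the points $(t_v,S_v\cdot x)$. For $F\subset G$, we sum over consecutive heights $t_v<t_w$ in $F\cup\{0,N\}$ and find
\[
\tau_A(F)+1=\sum\Big(1-\frac{|S_w-S_v|^2}{t_w-t_v}\Big)=\sum(p_v-p_w).
\]
The last sum does not depend on $F$, so $\tau_A(F)=\tau_A(\emptyset)=0$. By Lemma \ref{LP}(c), $AA^T=\Pi_G$.
\end{proof}

\subsection{Translating the sheets}
For $c\in\R^\V$ and $\xi\in\R^3$ let
\[
H_c(\xi):=\max_v(X_v\cdot\xi+c_v).
\]
The \emph{wall} $\mathcal W_{vw}(c)$ is the set where both $v$ and $w$ attain the maximum. If $vw$ is not an edge of $K$, the normal cones at $v$ and $w$ meet only at the origin, so the wall is contained in $B_{C_K|c|}$. We define
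\begin{equation}\label{deff}
f(c):=\sum_{\{v,w\}}d_{vw}\,\frac{\mathcal H^2(\mathcal W_{vw}(c))}{|X_v-X_w|},
\end{equation}
where the sum is over the pairs which are not edges. The function $f$ is continuous, because no three vertices are collinear. It is homogeneous of degree two, and it does not change if we add to $c_v$ an affine function of $X_v$.

\begin{lem}\label{Lf}
$f\ge0$.
\end{lem}

\begin{proof}
Let $\zeta$ be the logarithmic cutoff equal to $1$ in $B_R\subset\R^2$ and to $0$ outside $B_{R^2}$, with $R$ large. Let $\tilde u_i(x)$ be the slope on $[i-1,i]$ of the least concave majorant of the points
\[
\big(t_v,\ S_v\cdot x+\zeta(x)c_v\big),\qquad v\in\V.
\]
Then $\tilde U$ is Lipschitz and ordered, and $\tilde U=U$ outside $B_{R^2}$. Its chambers are the sets where a given $v$ maximizes $X_v\cdot(x,\lambda)+\zeta(x)c_v$. Two of them which are not joined by an edge of $K$ can touch only above $B_R$, and then they do so along $\mathcal W_{vw}(c)$.

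For a.e.\ $x$, the sheets of $\tilde U$ above $x$ correspond to the pairs $v,w$ of consecutive vertices of the majorant. Write $\Delta$ for the increment from $v$ to $w$. The sheet has multiplicity $\Delta t$, and it is the graph of a function $u$ with $\Delta t\,\nabla u=\Delta S+\Delta c\,\nabla\zeta$. So by \eqref{defd},
\[
\Delta t\,|\nabla u|^2+1=2\,\Delta S\cdot\nabla u+\frac{d_{vw}}{\Delta t}-\Delta p+\frac{(\Delta c)^2}{\Delta t}|\nabla\zeta|^2.
\]
We sum over the sheets, integrate over $B_{R^2}$, and subtract the same expression for $U$. The terms $\Delta p$ cancel. The terms $d_{vw}/\Delta t$ give the part of \eqref{deff} with $t_v\neq t_w$, since the vertical component of the unit normal to $\mathcal W_{vw}(c)$ has size $\Delta t/|X_v-X_w|$.

For the first term, consider the vector field on $\R^3$ which equals $(S_v,0)$ in the chamber $v$. The fields of $\tilde U$ and $U$ agree outside a compact set, so their divergences have the same integral. A sheet contributes $\int\Delta S\cdot\nabla u\,dx$ to this integral. The only other contributions come from the vertical walls of $\tilde U$, where $t_v=t_w$, and each of them equals
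\[
|S_v-S_w|\,\mathcal H^2(\mathcal W_{vw}(c))=-d_{vw}\,\frac{\mathcal H^2(\mathcal W_{vw}(c))}{|X_v-X_w|}\ge0.
\]
So the first term gives twice the part of \eqref{deff} with $t_v=t_w$, and this part is nonpositive. In conclusion,
\[
0\le J_N(\tilde U,B_{R^2})-J_N(U,B_{R^2})\le f(c)+C|c|^2\int|\nabla\zeta|^2,
\]
and we let $R\to\infty$.
\end{proof}

\subsection{An inequality for polytopes}
In this subsection $K\subset\R^3$ is any simplicial polytope, with $m$ vertices $X_v$. The matrix $d$ is any symmetric matrix which vanishes on the diagonal and on the edges, and $f$ is defined by \eqref{deff}. For almost every $c$, the upper faces of the convex hull of the points $(X_v,c_v)\in\R^4$ project onto a triangulation $T$ of $K$. The vectors $c$ which give the same $T$ form an open cone $\mathcal K_T$.

We use two classical facts.

\smallskip
(A) \emph{Brion's formula} (\cite{Bri}, \cite[Chapters 6 and 8]{Ba}). Let $D\subset\R^4$ be a simple polyhedron, and let $s$ be a linear function which is proper and bounded below on $D$, and nonconstant on each edge. If $\ell_1,\dots,\ell_4$ denote the edge directions at the vertex $z$, then
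\[
\int_De^{-s}=\sum_ze^{-s(z)}\,\frac{|\det(\ell_1,\dots,\ell_4)|}{s(\ell_1)\cdots s(\ell_4)}.
\]

(B) \emph{The signature of the volume} (a consequence of Minkowski's second inequality and its equality case, see \cite[Theorem 2.4 and the Appendix]{I}). If $0$ is interior to $K$, the Hessian of
\[
\mathrm{Vol}(h):=|\{\xi:\ X_v\cdot\xi\le h_v\text{ for all }v\}|
\]
at $h=\mathbf 1=(1,\dots,1)$ has one positive eigenvalue and corank $3$. So it has $m-4$ negative eigenvalues.

\begin{prop}\label{PHR}
The distribution $d:D^2f=\sum_{v,w}d_{vw}\p_v\p_wf$ is nonnegative on $\R^\V$. On each $\mathcal K_T$ it is a constant, which is positive if $d_{vw}\ne0$ for some edge $vw$ of $T$.
\end{prop}

\begin{proof}
Translating $K$ does not change the walls, so we may place the origin at a generic interior point of $K$. Fix $T$. For a tetrahedron $\sigma\in T$, let $\beta^\sigma\in\R^\V$ be the barycentric coordinates of the origin with respect to $\sigma$, extended by zero to the other vertices. Put
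\[
a_\sigma:=\Big(6|\sigma|\prod_{v\in\sigma}\beta_v^\sigma\Big)^{-1},\qquad q_\sigma:=\sum_{v,w}d_{vw}\beta^\sigma_v\beta^\sigma_w.
\]
Since the origin is generic, $\beta^\sigma_v\ne0$ for $v\in\sigma$, and $q_\sigma\ne0$ unless $d$ vanishes on all the edges of $\sigma$.

\emph{Step 1: a formula for $f$.} For $c\in\mathcal K_T$ the polyhedron $D=\{(\xi,s):s\ge H_c(\xi)\}$ is simple, and its vertices correspond to the tetrahedra of $T$. At the vertex $\sigma$ we use the coordinates $r_v=s-X_v\cdot\xi-c_v\ge0$, $v\in\sigma$. Their Jacobian is $6|\sigma|$, and
\begin{equation}\label{slope}
s=\beta^\sigma\cdot c+\sum_{v\in\sigma}\beta_v^\sigma r_v.
\end{equation}
By (A),
\begin{equation}\label{brion}
I(c):=\int_{\R^3}e^{-H_c}\,d\xi=\int_De^{-s}=\sum_\sigma a_\sigma e^{-\beta^\sigma\cdot c}\qquad\text{in }\mathcal K_T.
\end{equation}
Now $\p_vI$ is minus the integral of $e^{-H_c}$ over the set where $v$ attains the maximum. Hence, for $v\neq w$,
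\[
\p_v\p_wI=\frac1{|X_v-X_w|}\int_{\mathcal W_{vw}(c)}e^{-H_c}\,d\mathcal H^2.
\]
Therefore $d:D^2I=2f(c)+O(|c|^3)$ as $c\to0$ in $\mathcal K_T$. On the other hand, $d:D^2I=\sum a_\sigma q_\sigma e^{-\beta^\sigma\cdot c}$. Comparing the terms of degree one and two, we obtain
\begin{equation}\label{orth}
\sum_\sigma a_\sigma q_\sigma\,\beta^\sigma=0,\qquad f(c)=\frac14\sum_\sigma a_\sigma q_\sigma(\beta^\sigma\cdot c)^2\quad\text{in }\mathcal K_T.
\end{equation}
In particular $d:D^2f=\frac12\langle q,q\rangle$ in $\mathcal K_T$, where
\[
\langle q,q'\rangle:=\sum_\sigma a_\sigma q_\sigma q'_\sigma
\]
is a nondegenerate form on $\R^T$.

\emph{Step 2: the form has exactly $m-4$ negative squares.} By \eqref{slope}, the negative coordinates of $\beta^\sigma$ correspond to the edges of $D$ at $\sigma$ along which $s$ decreases. Each of the $m$ facets of $D$ is unbounded and $s$ is proper, so $s$ has no maximum on a facet. Hence no $\beta^\sigma$ has three negative coordinates, and $a_\sigma<0$ exactly when $\beta^\sigma$ has one negative coordinate. The vertex $\sigma$ is the minimum point of $s$ on the facet $\{r_v=0\}$ if and only if $\beta_w^\sigma>0$ for all $w\in\sigma\setminus\{v\}$. Each facet has one minimum point. The minimum point of $s$ on $D$ accounts for four facets, each $\sigma$ with $a_\sigma<0$ accounts for one, and the other vertices account for none. So exactly $m-4$ of the $a_\sigma$ are negative.

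\emph{Step 3: positivity.} We have $I(c)=\int e^{-s}\,\mathrm{Vol}(s\mathbf 1-c)\,ds$. The function $\mathrm{Vol}$ is homogeneous of degree three, and it is a polynomial near $\mathbf 1$ because $K$ is simplicial. So the quadratic term of $I$ at $c=0$ is $\frac12D^2\mathrm{Vol}(\mathbf 1)(c,c)$. Comparing with \eqref{brion}, we find
\[
\langle Lc,Lc\rangle=D^2\mathrm{Vol}(\mathbf 1)(c,c),\qquad Lc:=(\beta^\sigma\cdot c)_{\sigma\in T},
\]
first in $\mathcal K_T$ and then for all $c$. By (B), the range of $L$ contains a negative definite subspace of dimension $m-4$. By Step 2, the orthogonal complement of this subspace is positive definite. The first identity in \eqref{orth} says that $q$ is orthogonal to the range of $L$. Hence $\langle q,q\rangle>0$ unless $q=0$. This proves the assertion about $\mathcal K_T$, and shows that the constant there is always nonnegative.

\emph{Step 4: the boundaries of the cones $\mathcal K_T$.} Suppose first that no four vertices of $K$ are coplanar. Each wall in \eqref{deff} is then a bounded polygon, cut out by half-planes with fixed and pairwise nonparallel directions, whose positions depend linearly on $c$. The derivatives of the area with respect to these positions are the side lengths, which are continuous. So $f$ is $C^1$ and piecewise quadratic, and $d:D^2f\ge0$ as a distribution. In general, we move the vertices slightly into general position and keep $d$ fixed. The edges of the simplicial polytope $K$ do not change, and the corresponding functions converge locally uniformly to $f$. So the inequality passes to the limit.
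\end{proof}

\begin{proof}[Proof of Theorem \ref{T2d}]
By Lemma \ref{Ld0} it suffices to show that the matrix \eqref{defd} vanishes. Let $\chi^k\in\R^\V$ be the indicator function of $\{v:t_v\ge k\}$, so that
\[
|t_v-t_w|=\sum_{k=1}^N(\chi^k_v-\chi^k_w)^2.
\]
For $a,b\in\R^\V$, with $ab$ their pointwise product, we have the identity of directional derivatives
\[
\sum_{v,w}(a_v-a_w)(b_v-b_w)\,\p_v\p_w=2\,\p_{ab}\,\p_{\mathbf 1}-2\,\p_a\p_b.
\]
The function $f$ is constant in the directions given by $\mathbf 1$, $t$ and the components of $S$. Hence only the first term of \eqref{defd} contributes, and
\begin{equation}\label{lap}
d:D^2f=-2\sum_{k=1}^N\p^2_{\chi^k}f.
\end{equation}

Suppose that $d\ne0$. If some height is shared by several vertices, let $\V^*$ be the set of all vertices of that height. Otherwise, let $\V^*$ be any pair $\{v,w\}$ with $d_{vw}\ne0$. In both cases $d_{vw}\ne0$ for all distinct $v,w\in\V^*$. Moreover, the indicator function $c^*$ of $\V^*$ depends only on the height, so up to a constant it equals $\sum a_k^*\chi^k$ for some $a^*\in\R^N$.

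The convex hull of $\V^*$ is a face of the subdivision of $K$ induced by $c^*$, and the triangulations induced by nearby vectors $c$ refine this subdivision. So each of them has an edge with both endpoints in $\V^*$. By Proposition \ref{PHR}, $d:D^2f\ge\delta>0$ in a neighborhood of $c^*$, and $d:D^2f\geq0$ everywhere.

We mollify $f$, restrict it to the span of the $\chi^k$, and pass to the limit. By \eqref{lap}, the continuous function
\[
\phi(a):=f\Big(\sum_ka_k\chi^k\Big),\qquad a\in\R^N,
\]
is superharmonic, and $\Delta\phi\le-\delta/2$ near $a^*$. But $\phi\ge0=\phi(0)$ by Lemma \ref{Lf}, so $\phi\equiv0$ by the strong maximum principle. This is a contradiction.
\end{proof}

\section{Partial regularity}\label{S5}

\begin{proof}[Proof of Theorem \ref{TPR}]
At a regular point, each cluster is close to a projection cone at some scale. Theorem \ref{Teps} gives the stated form of the cluster, and \eqref{allreg} shows that $\Sigma$ is closed. The closeness and the strict separation of the clusters persist under small uniform perturbations. Hence:
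\begin{equation}\label{usc}
\text{if $U_m\to U$ locally uniformly, $x_m\in\Sigma(U_m)$ and $x_m\to x$, then $x\in\Sigma(U)$.}
\end{equation}
By Theorems \ref{T2d} and \ref{known}(vi), a minimizing cone which depends on at most two variables is a projection cone. So $\Sigma=\emptyset$ if $n\le2$.

For $n\geq 3$ we use Federer's dimension reduction \cite{F}. Suppose that $\mathcal H^s(\Sigma)>0$ for some $s>n-3$, and take a point $x_0\in\Sigma$ of positive upper $\mathcal H^s_\infty$-density. A singular point near $x_0$ is singular for one of the finitely many clusters at $x_0$. So by \eqref{usc} one of these clusters has a blow-up whose singular set has positive $\mathcal H^s$ measure. If this cone is invariant along a subspace of dimension at most $n-3$, we repeat the argument at a density point outside that subspace. We obtain a cone, possibly with fewer membranes, which is invariant in one more direction. Eventually we reach a cone which depends on two variables and has singular points. It is a projection cone, so all its points are regular by \eqref{allreg} and scaling, a contradiction.

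Let $n=3$, and suppose that $x_m\to x_0$ with $x_m\in\Sigma\setminus\{x_0\}$. Along a subsequence, the $x_m$ are singular for the same cluster at $x_0$. We blow up this cluster at the scales $|x_m-x_0|$, and by \eqref{usc} we get a cone with a singular point on $\p B_1$. But the blow-ups of the clusters at that point depend on two variables, so the point is regular. Hence $\Sigma$ is locally finite.
\end{proof}

\section{A singular cone in three dimensions}\label{S6}

We now prove Theorem \ref{Tsharp}. In this section $N$ is large, and \emph{the constants $c$, $C$ do not depend on $N$}.

\subsection{The cone}
Let $G:=\{1,2,3,N-1\}$, and let $\mathbf e_1,\dots,\mathbf e_N$ be the standard basis of $\R^N$. The unit vectors
\[
\xi:=\frac{\mathbf e_1-\mathbf e_2}{\sqrt2},\qquad\xi':=\frac{\mathbf e_4+\dots+\mathbf e_{N-1}-(N-4)\mathbf e_N}{\sqrt{(N-4)(N-3)}}
\]
form an orthonormal basis of the orthogonal complement of $E_{\{2,3\}}$ in $E_G$. We identify $\R^3$ with $E_{\{2,3\}}\times\R$, and define
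\[
A(z,h):=z+h(\xi-\xi'),\qquad U(x):=P(Ax).
\]
Then $AA^T=\Pi_G-\xi\otimes\xi'-\xi'\otimes\xi$, so
\[
\tau_A(F)=\tr\big(\Pi_F(\mathrm{Id}-\Pi_G)\big)+2\,\xi'\cdot\Pi_F\xi.
\]
The first term vanishes if $F\subset G$. If $j\in F\setminus G$, then $4\le j\le N-2$, and this term is at least
\[
|\omega_j-\Pi_G\omega_j|^2=\frac{j-3}{j}\cdot\frac{N-1-j}{N-j}\cdot\frac N{N-4}\ge\frac18.
\]
The second term vanishes if $1\notin F$. If $1\in F$ and $l$ is the next element of $F\cup\{N\}$, then
\[
\sqrt2\,\Pi_F\xi=\mathbf e_1-\frac{\mathbf e_2+\dots+\mathbf e_l}{l-1}.
\]
So the second term vanishes for $l\in\{2,3,N\}$, and it lies in $[-2/N,0]$ in all cases. With $F^*:=\{1,N-1\}$, we conclude that
\begin{equation}\label{tau3}
\tau_A(F)=0\ \text{ if }F\subset G,\ F\ne F^*,\qquad\tau_A(F^*)\ge-\frac2N,\qquad\tau_A(F)\ge\frac1{10}\ \text{ if }F\not\subset G.
\end{equation}
Thus the calibration can fail only where $F=F^*$. The next lemma shows that a competitor cannot enter this phase cheaply.

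\begin{lem}\label{LS}
Let $V\in H^1_{loc}(\R^3;\C)$ agree with $U$ outside a compact set, and put
\[
e:=|\nabla V-\Pi_{F(V)}A|^2+\tfrac1{10}\chi_{\{F(V)\not\subset G\}}.
\]
Then $|\{F(V)=F^*\}|\le CN^{2/3}\int_{\R^3}e$.
\end{lem}

\begin{proof}
The function $e$ has compact support, since it vanishes for $V=U$. The vector $y=Ax$ satisfies $y_4=\dots=y_{N-1}=:y_*$ and $(\xi+\xi')\cdot y=0$. Hence
\begin{equation}\label{coord}
y=y_*(1,\dots,1)+\big(\hat x_1,\hat x_2,\hat x_3,0,\dots,0,\mu(\hat x_1-\hat x_2)\big),\qquad\mu:=\sqrt{\frac{N-3}{2(N-4)}},
\end{equation}
where $\hat x_i:=y_i-y_*$. We have $\frac12<\mu<\frac34$. The $\hat x_i$ are linear coordinates on $\R^3$, with $c|x|\le|\hat x|\le C|x|$.

\emph{Step 1: estimates along rays.} For each $j\in G$ there is a set $\Lambda_j\subset\p B_1$ of measure at least $c$ such that, for $\nu\in\Lambda_j$ and $y=A\nu$, all the differences in \eqref{chord} are at least $c$. Indeed, by \eqref{coord} we can take the directions with $\hat x$ near $(3,2,1)$ for $j=1,2,3$, and those with $\hat x$ near $(0,1,0)$ for $j=N-1$. In particular, for $\nu\in\Lambda_j$,
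\begin{equation}\label{four}
g_j(U(\nu))>0.
\end{equation}

Let $\sigma_j:=s_j(V-Ax)$. For $j\in G$ the functionals $s_j$ and $g_j$ on $E$ have norm at most $2$. As in \eqref{R1}--\eqref{R2}, for $\nu\in\Lambda_j$ we have $\p_\nu\sigma_j\le C\sqrt e$ a.e.\ in $\R^3$, and
\[
|\p_\nu\sigma_j|\le C\sqrt e,\qquad\p_\nu g_j(V)\ge c-C\sqrt e\qquad\text{a.e.\ in }\{g_j(V)>0\}.
\]
By \eqref{four}, $\sigma_j(x+t\nu)=0$ for large $t$. Therefore, for a.e.\ $x$,
\[
\sigma_j(x)\ge-C\int_0^\infty\sqrt e(x+t\nu)\,dt.
\]
If in addition $g_j(V(x))>0$ and $\mathcal M_\nu e(x)\le\delta_0$, with $\delta_0$ a small constant, then the gap $j$ stays open along the whole ray, as in \eqref{ray}. In this case $|\sigma_j(x)|\le C\int_0^\infty\sqrt e(x+t\nu)\,dt$.

Let $Z$ be the set of points $x$ such that, for some $j\in G$, we have $\mathcal M_\nu e(x)>\delta_0$ for at least half of the $\nu\in\Lambda_j$. By the weak type inequality and Fubini's theorem, $|Z|\le C\int e$. For a.e.\ $x\notin Z$ we average over the remaining directions and obtain, for $j\in G$,
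\begin{equation}\label{riesz}
\sigma_j(x)\ge-C\,\mathcal I(x),\qquad|\sigma_j(x)|\le C\,\mathcal I(x)\ \text{ if }g_j(V(x))>0,
\end{equation}
where
\[
\mathcal I(x):=\int_{\R^3}\frac{\sqrt{e(x')}}{|x-x'|^2}\,dx',\qquad\|\mathcal I\|^2_{L^6}\le C\int e
\]
by the Hardy--Littlewood--Sobolev inequality.

\emph{Step 2: the location of the phase $F^*$.} Let $x$ satisfy \eqref{riesz} and $F(V(x))=F^*$. Then $V(x)=(z_1,z_*,\dots,z_*,z_N)$ with $z_1>z_*>z_N$. Write $y=Ax$, $\mathcal I=\mathcal I(x)$ and $R:=2z_*-y_2-y_3$. The bounds for $\sigma_1$ and $\sigma_{N-1}$ give
\[
|z_1-y_1|+|z_N-y_N|+|R+(N-4)(z_*-y_*)|\le C\mathcal I.
\]
Together with $z_1>z_*$ and the lower bounds for $\sigma_2$ and $\sigma_3$, this gives
\begin{equation}\label{three}
y_1-z_*\ge-C\mathcal I,\qquad z_*-y_2\ge-C\mathcal I,\qquad R\ge-C\mathcal I.
\end{equation}
On the other hand, by \eqref{coord} and $z_N<z_*$,
\[
\mu(y_1-y_2)=y_N-y_*\le z_*-y_*+C\mathcal I\le-\frac R{N-4}+C\mathcal I,
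\]
that is
\[
\mu(y_1-z_*)+\mu(z_*-y_2)+\frac R{N-4}\le C\mathcal I.
\]
By \eqref{three}, each of these three terms is bounded in absolute value by $C\mathcal I$. Then also $|z_*-y_*|\le C\mathcal I$, and we conclude that
\[
|\hat x_1|+|\hat x_2|+\frac{|\hat x_3|}N\le C\,\mathcal I(x).
\]

\emph{Step 3: the measure estimate.} We distinguish between $\mathcal I(x)\le t$ and $\mathcal I(x)>t$. For any $t>0$,
\[
|\{F(V)=F^*\}|\le C\int e+CNt^3+Ct^{-6}\Big(\int e\Big)^3.
\]
We choose $t^9=N^{-1}(\int e)^3$, or let $t\to0$ if $\int e=0$.
\end{proof}

\subsection{Minimality}

\begin{proof}[Proof of Theorem \ref{Tsharp}]
Lemma \ref{LS} with $V=U$ shows that $\{F(U)=F^*\}$ is a null set. So $e_A(U)=0$ a.e., by \eqref{cal} and \eqref{tau3}. Let $V$ be a competitor which agrees with $U$ outside a ball $B$. As before, we may assume that it takes values in $\C$. By \eqref{cal}, \eqref{tau3} and Lemma \ref{LS},
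\[
J_N(V,B)-J_N(U,B)=\int_Be_A(V)\ge\int e-\frac2N\,|\{F(V)=F^*\}|\ge\big(1-CN^{-1/3}\big)\int e.
\]
Thus $U$ is a minimizing cone when $N$ is large.

By \eqref{four}, each of the four gaps in $G$ is open somewhere. A projection cone with this property has rank at least four, and so it cannot be a function of three variables. Hence neither $U$ nor its trivial extension to $\R^n$ is a projection cone. This extension is a minimizer by Theorem \ref{known}(vi), and it is its own blow-up at each point of $\{0\}\times\R^{n-3}$. So its singular set contains this subspace, and has dimension $n-3$ by Theorem \ref{TPR}.
\end{proof}

\end{document}
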